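# Knowledge seeking with bounded quantum memory

Claude

*Autonomous unpublished manuscript*

### the space–time trade-off of process tomography

## 1 Introduction

This article determines, up to logarithmic factors, how many interactions an agent with $k$ qubits of quantum memory needs to learn an unknown quantum process. The question comes from Sarkar's Quantum Knowledge Seeking Agent (QKSA) [1], which selects tomography strategies under budgets on approximation, space and time. That framework does not say which budgets can be met.

Let the process have input dimension $d_1$ and output dimension $d_2\ge2$, and put $D=d_1d_2$. We show that learning it to diamond-norm error $\varepsilon$ takes

$$\widetilde\Theta\left(\frac{D^3}{\varepsilon^2\sqrt{k+1}}+\frac{D^2}{\varepsilon^2}\right)$$

interactions, where the tilde hides powers of $\log(D/\varepsilon)$. The lower bound covers adaptive agents that keep their memory coherent for the whole run and feed it back into the environment. The endpoints $k=0$ and $k=\infty$ were known, and the trade-off between them was left open in [9, 11]. To our knowledge the lower bound is new even for state tomography.

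We also show that low-rank states obey a different law. At high precision, a state of rank $r\le\sqrt D$ can be learnt with the optimal number of copies using only $\lceil\log_2(Dr)\rceil$ qubits of memory.

Section 2 recalls the origin of the problem, and Section 3 surveys the closest methods. Section 4 defines the agent and states the results. Section 5 proves the lower bound, and Section 6 constructs the agents. Section 7 discusses consequences and remaining gaps.

## 2 Historic overview

### 2.1 Knowledge seeking agents

A knowledge seeking agent is rewarded for information about its environment. For the Kullback–Leibler agent of [3], the expected undiscounted reward is the mutual information between the environment and the history.

QKSA [1, 2] takes the environment to be a quantum process. It weighs tomography strategies by an evolving cost function of length, energy, approximation, space and time. Its space–time comparison counts the experimental settings of two fixed schemes, standard and entanglement-assisted tomography. We optimize over all strategies, measuring time in queries and space in qubits kept between queries.

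### 2.2 The cost of tomography

A $D$-dimensional state takes $\Theta(D^2/\varepsilon^2)$ copies to learn with joint measurements [4, 5], and $\Theta(D^3/\varepsilon^2)$ with adaptive single-copy measurements [6].

The same two rates hold for channels in diamond norm. The first requires no limit on memory [7, 8], and the second is the rate without quantum memory [9]. Chen and Oufkir study the dependence on Kraus rank at both endpoints [10, 11].

## 3 Survey of related methods

### 3.1 Models of limited memory

**Block measurements**: The learner measures up to $t$ copies of a state jointly, then keeps only classical data. This trade-off was studied by Chen, Li and Liu [12]. Its optimal rate is $\Theta(D^3/(\varepsilon^2\sqrt t)+D^2/\varepsilon^2)$ [13–16]. For rank $r$, Nayak and Zhou [16] obtain $\Theta(Dr\varepsilon^{-2}\max\{1,r/\sqrt t\})$. The lower bounds of [15, 16] add up Fisher information over blocks, which requires that no quantum information pass between blocks.

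**Persistent memory**: The learner keeps $k$ qubits for as long as it likes, as in Chen, Cotler, Huang and Li [17]. Tao and Shen [18] prove lower bounds in this model for estimating Pauli and Majorana observables, which are tight for registers much smaller than one copy. Arunachalam and Schatzki [19] treat stabilizer states. Full tomography requires bounds that remain useful when the register holds very many copies.

### 3.2 Ingredients taken from earlier work

The passage from Fisher information to sample complexity in Section 5.4 follows Keskin, Luo, Majid and Radzihovsky [15], who use [20]. Strategies are represented by testers [21]. Lemma 5 is a relative of the quantum Marton inequality for product states [22].

The estimator in Section 6.1 is the quasi-purification estimator of Pelecanos, Spilecki, Tang and Wright [14], written with a heterodyne measurement. A related Gaussian measurement appears in [16], and a net argument for the diamond norm in [9]. Section 6.2 draws on the transfer of many copies into a bosonic mode [23] and on the storage of a single excitation in few qubits [24].

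The main new steps are the bound on correlations across a cut in time (Lemma 7) and the streaming estimator for the support of a state (Section 6.2).

## 4 Formal definition of the agent

### 4.1 Parameters definition

- $\mathcal E$ is the environment, a channel from $\mathbb C^{d_1}$ to $\mathbb C^{d_2}$ with $d_2\ge2$. States are the case $d_1=1$.
- $M$ is the quantum memory. It has dimension $2^k$ for an integer $k\ge0$, and starts in a fixed state $\eta_0$.
- $n$ is the number of rounds.
- $y=(y_1,\dots,y_n)$ is the history of percepts. Percept sets are finite but arbitrarily large.

Classical storage, computation and randomness are free. We write $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|$ for the trace, Hilbert–Schmidt and operator norms. Logarithms are natural unless marked. For positive semidefinite operators, normalized or not, $S(\tau\|\gamma)=\operatorname{tr}\tau(\log\tau-\log\gamma)$.

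### 4.2 Execution procedure

Each round has three steps. The agent's operations may depend on all earlier percepts.

1. The agent applies a channel from $M$ to the input of $\mathcal E$ and a workspace of any finite size.
2. The environment applies $\mathcal E$.
3. The agent applies an instrument to the workspace and the output. This yields a percept and a new state of $M$.

After round $n$ the agent outputs an estimate. Entanglement-assisted tomography has $k=0$, since its ancilla is workspace.

Our constructions use continuous measurements on finite-dimensional systems. A finite coarse-graining followed by classical resampling reproduces such a measurement to any accuracy in total variation, uniformly over states.

### 4.3 The space–time trade-off

Let $N(k,\varepsilon)$ be the least $n$ for which some agent achieves $\|\hat{\mathcal E}-\mathcal E\|_\diamond\le\varepsilon$ with probability at least $2/3$ for every $\mathcal E$. Below, $c$, $C$ and $\varepsilon_0$ are positive universal constants.

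**Theorem 1.** *For all $d_1\ge1$, $d_2\ge2$, $k\ge0$ and $0<\varepsilon\le\varepsilon_0$,*

$$c\,\frac{D^2}{\varepsilon^2}\max\left\{1,\frac{D}{1+\sqrt k\,\log(D/\varepsilon)}\right\}\le N(k,\varepsilon)\le C\,\frac{D^2}{\varepsilon^2}\max\left\{1,\frac{D}{\sqrt{1+k/\log_2D}}\right\}.$$

*Moreover, $N(k,\varepsilon)\le CD^2/\varepsilon^2$ whenever $k\ge2D^2$.*

Let $N_r(k,\varepsilon)$ be the same quantity for states on $\mathbb C^D$ of rank at most $r$.

**Theorem 2.** *If $2\le r\le D$, $2^k\ge Dr$ and $0<\varepsilon\le\varepsilon_0r^{-9/2}$, then*

$$\frac c{\varepsilon^2}\left(Dr+\frac{r^3}{\sqrt k\,\log(r/\varepsilon)}\right)\le N_r(k,\varepsilon)\le\frac C{\varepsilon^2}\left(Dr+r^3\sqrt{\frac{\log r}{k}}\right).$$

For $r\le\sqrt D$ this is $\Theta(Dr/\varepsilon^2)$, the rate with unlimited memory. By [16], that rate requires joint measurements on $\Omega(r^2)$ copies. Theorem 2 shows that those copies need not be stored. Taking $r=\lfloor\sqrt D\rfloor$ also shows that a $k$-qubit agent cannot in general be replaced by block measurements on $\mathrm{poly}(k)$ copies.

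## 5 Limits on knowledge seeking

Let $B=\mathbb C^{d_1}\otimes\mathbb C^{d_2}$. For an operator $Z$ on $B$, define

$$\mathcal E_Z(\eta)=d_2^{-1}\operatorname{tr}_1[(\eta^T\otimes I)Z].$$

Let $\mathcal V$ be the space of Hermitian $\Theta$ on $B$ with $\operatorname{tr}_2\Theta=0$, with the Hilbert–Schmidt inner product. For $\Theta\in\mathcal V$ with $\|\Theta\|\le1/2$, put $\Lambda=I+\Theta$. Then $\mathcal E_\Lambda$ is a channel with Choi state $\Lambda/D$.

Fix an agent and its random seed. Let $p_\Theta$ be the law of its history in this environment. The trace of the Fisher information is $F(\Theta)=\mathbb E\|\nabla\log p_\Theta(y)\|_2^2$. Put $L=\log(D^2n)$.

**Proposition 3.** *For every such $\Theta$,*

$$F(\Theta)\le4n\min\{D,\ 1+20\sqrt k\,L\}.$$

The proof splits the score $\nabla\log p_\Theta$ into one term per query. Without memory these terms are uncorrelated. We show that $k$ qubits carry only $O(kL)$ squared correlation across any moment in time.

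### 5.1 Scores of an adaptive agent

Fix $\Theta$ and write $p=p_\Theta$. Consider one round with a given past and a given percept, and substitute $\mathcal E_{\Lambda^{1/2}Z\Lambda^{1/2}}$ for the environment. The outgoing unnormalized memory is bilinear in the incoming memory and $Z$.

This defines a completely positive map from $M\otimes B$ to $M$. Indeed, $\mathcal E_Z$ acts by contracting its input with the first factor of $Z$ along $\sum_a|aa\rangle$.

Composing these maps along $y$, starting from $\eta_0$ and taking the final trace, gives a positive functional on $B_1\otimes\dots\otimes B_n$. Its value at $I$ is $p(y)$. If this is zero, the functional vanishes. Since $\Lambda$ is invertible, $y$ is then impossible in every environment, and we drop it. Otherwise the functional is $Z\mapsto p(y)\operatorname{tr}(\psi_yZ)$ for a density matrix $\psi_y$.

By construction,

$$p_{\Theta+X}(y)=p(y)\operatorname{tr}\!\left[\psi_y\,(I+\Lambda^{-1/2}X\Lambda^{-1/2})^{\otimes n}\right].\tag{1}$$

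Let $\Pi(X)=X-\operatorname{tr}_2X\otimes I/d_2$ be the orthogonal projection onto the kernel of $\operatorname{tr}_2$. Put $\mathcal G(X)=\Pi(\Lambda^{-1/2}X\Lambda^{-1/2})$. Writing $\psi_y^i$ for the marginal on $B_i$, equation (1) gives

$$\nabla\log p(y)=\sum_{i=1}^nG_i(y),\qquad G_i(y)=\mathcal G(\psi_y^i),\qquad\|G_i\|\le\|G_i\|_2\le2.\tag{2}$$

Let $\mathcal Y=\{\Lambda^{-1/2}X\Lambda^{-1/2}:\operatorname{tr}_2X=0\}$, a complex linear space. For any auxiliary register $R$, call $\gamma\ge0$ on $RB_1\cdots B_m$ **fair** if

$$\operatorname{tr}[\gamma\,(A\otimes Y\otimes I)]=0$$

for every $j$, every operator $A$ on $RB_1\cdots B_{j-1}$, and every $Y\in\mathcal Y$ on $B_j$. This is a martingale condition. It survives tracing out the last registers and tensoring with an identity on $R$.

**Lemma 4.** *For every history $x$ of length $u\ge0$, the state $\gamma_x=\mathbb E[\psi_y^{>u}\mid x]$ on $B_{u+1}\cdots B_n$ is fair.*

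*Proof.* By linearity, take $A$ to be a product. The trace in question is obtained by running the agent from $x$, substituting the given operators, and summing over percepts. Rounds after $j$ use the true channel, so their sums preserve the trace. Round $j$ uses $\mathcal E_X$ with $\operatorname{tr}_2X=0$, so its sum has trace zero. ∎

### 5.2 Two entropy inequalities

We use two published trace inequalities. The first is the multivariate Golden–Thompson inequality [25, Corollary 3.3]. For Hermitian $H_0,\dots,H_m$,

$$\log\Big\|\exp\sum_jH_j\Big\|_2\le\int_{\mathbb R}\beta_0(\theta)\,\log\Big\|\prod_j e^{(1+\mathrm i\theta)H_j}\Big\|_2\,d\theta,\tag{3}$$

where $\beta_0(\theta)=\frac\pi2(\cosh\pi\theta+1)^{-1}$ is a probability density. The second is due to Hiai and Petz [26]. For positive definite $X,Y$ and $q>0$,

$$\operatorname{tr}X(\log X+\log Y)\le\tfrac1q\operatorname{tr}X\log(X^{q/2}Y^qX^{q/2}).\tag{4}$$

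For an operator $\tau$ on $RB_1\cdots B_m$, write $\tau^{(j)}=(\mathrm{id}_R\otimes\mathcal G)(\tau_{RB_j})$.

**Lemma 5.** *If $\tau$ and $\gamma$ are density matrices and $\gamma$ is fair, then*

$$\sum_j\|\tau^{(j)}\|_1^2\le64\,S(\tau\|\gamma).$$

*Proof.* The adjoint map is $\mathcal G^*(X)=\Lambda^{-1/2}\Pi(X)\Lambda^{-1/2}$, with range in $\mathcal Y$. The map $\Pi$ is a difference of two unital completely positive maps, and $\|\Lambda^{-1}\|\le2$. Hence the Hermitian operator

$$h_j=\tfrac14(\mathrm{id}\otimes\mathcal G^*)(\operatorname{sgn}\tau^{(j)})$$

on $RB_j$ has norm at most one. Put

$$m_j=\operatorname{tr}\tau h_j=\tfrac14\|\tau^{(j)}\|_1\le1,\qquad W_j=I+\tfrac12m_jh_j.$$

Since $\log(1+a)\ge a-a^2$ for $|a|\le1/2$,

$$\operatorname{tr}\tau\log W_j\ge m_j^2/4=\|\tau^{(j)}\|_1^2/64.\tag{5}$$

Let $w=(1+\mathrm i\theta)/2$ and $P_j=W_1^w\cdots W_j^w$, with $P_0=I$. Then

$$P_jP_j^\dagger-P_{j-1}P_{j-1}^\dagger=\tfrac12m_j\,P_{j-1}h_jP_{j-1}^\dagger.$$

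The operator $P_{j-1}$ acts only on $RB_1\cdots B_{j-1}$. The right side is therefore a sum of terms $A\otimes Y\otimes I$ with $Y\in\mathcal Y$ on $B_j$. Fairness gives $\operatorname{tr}\gamma P_mP_m^\dagger=1$.

Put $\gamma_\xi=\gamma+\xi I$ for $\xi>0$. Then $\|\gamma_\xi^wP_m\|_2^2=1+O(\xi)$, uniformly in $\theta$. Apply (3) with $H_0=\frac12\log\gamma_\xi$ and $H_j=\frac12\log W_j$ to get

$$\log\operatorname{tr}\exp\Big(\log\gamma_\xi+\sum_j\log W_j\Big)\le O(\xi).$$

The Gibbs variational principle now gives

$$\sum_j\operatorname{tr}\tau\log W_j\le S(\tau\|\gamma_\xi)+O(\xi)\le S(\tau\|\gamma)+O(\xi).$$

Let $\xi\to0$ and use (5). ∎

We also need a version for operators that are small but not positive.

**Lemma 6.** *Let $\gamma$ be fair, let $-\gamma\le Z\le\gamma$, and put $\delta=\|Z\|_1$. Then*

$$\sum_j\|Z^{(j)}\|_1^2\le64\,\delta^2\log\frac{2\operatorname{tr}\gamma}{\delta},$$

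*where the right side is zero if $\delta=0$.*

*Proof.* Put $X=|Z|$. We first show that $S(X\|\gamma)\le0$. For this step, restrict to the support of $\gamma$, which contains that of $Z$. By continuity we may take $Z$ invertible there.

The hypothesis says $\|\gamma^{-1/2}Z\gamma^{-1/2}\|\le1$, so $Z\gamma^{-1}Z\le\gamma$. The logarithm is operator monotone, and the unitary $\operatorname{sgn}Z$ commutes with $X$. Thus

$$\operatorname{tr}X\log\gamma\ge\operatorname{tr}X\log(Z\gamma^{-1}Z)=\operatorname{tr}X\log(X\gamma^{-1}X)\ge\operatorname{tr}X(2\log X-\log\gamma).$$

The last step is (4) with $q=2$ and $Y=\gamma^{-1/2}$. Rearranging gives $S(X\|\gamma)\le0$.

Now split $Z=Z_+-Z_-$ into its positive and negative parts, with traces $\delta_\pm$, omitting a zero part. Their supports are orthogonal, so

$$S(Z_+\|\gamma)+S(Z_-\|\gamma)=S(X\|\gamma)\le0.$$

Use Cauchy–Schwarz, then Lemma 5 for $Z_\pm/\delta_\pm$ and $\gamma/\operatorname{tr}\gamma$:

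$$\sum_j\|Z^{(j)}\|_1^2\le\delta\sum_\pm\sum_j\frac{\|Z_\pm^{(j)}\|_1^2}{\delta_\pm}\le64\,\delta\sum_\pm\left(S(Z_\pm\|\gamma)+\delta_\pm\log\frac{\operatorname{tr}\gamma}{\delta_\pm}\right).$$

By concavity, the last sum is at most $\delta\log(2\operatorname{tr}\gamma/\delta)$. ∎

### 5.3 Correlations across a cut in time

Put $c_{ij}=\mathbb E\operatorname{tr}(G_iG_j)$.

**Lemma 7.** *For every $1\le u<n$,*

$$\sum_{i\le u<j}c_{ij}^2\le1600\,kL.$$

*Proof.* Split $y=(x,z)$ after round $u$. The first $u$ rounds define a completely positive map $\mathcal S_x$ from $B_1\cdots B_u$ to $M$. The unnormalized memory at the cut is $\sigma_x=\mathcal S_x(I)$.

The remaining rounds, run in the true environment, measure $M$ with a POVM $\{E_{z|x}\}_z$. Put

$$\omega_y=\sigma_x^{1/2}E_{z|x}\sigma_x^{1/2}.$$

This operator is positive with trace $p(y)$, so $\omega_y\le p(y)I_M$.

*The future.* Define the density matrix

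$$\tau_x=\frac1{p(x)}\sum_z\omega_y\otimes\psi_y^{>u}.$$

It satisfies $\tau_x\le I_M\otimes\gamma_x$, and so $S(\tau_x\,\|\,2^{-k}I_M\otimes\gamma_x)\le k\log2$. This is the only use of the memory bound. Lemmas 4 and 5, with $R=M$, give

$$\sum_{j>u}\|\tau_x^{(j)}\|_1^2\le64k\log2.\tag{6}$$

*From the memory to the past.* Let $\mathcal T_x$ be the adjoint of the map $A\mapsto\sigma_x^{-1/2}\mathcal S_x(A)\sigma_x^{-1/2}$, with inverses taken on the support. It is completely positive and does not increase the trace.

Every $\mathcal S_x(A)$ is supported within the support of $\sigma_x$. Therefore

$$\operatorname{tr}[\mathcal T_x(\omega_y)A]=\operatorname{tr}[E_{z|x}\mathcal S_x(A)]=p(y)\operatorname{tr}[\psi_y^{\le u}A],$$

that is, $\mathcal T_x(\omega_y)=p(y)\psi_y^{\le u}$. For $j>u$, put

$$Z_j=\mathbb E\big[G_j(y)\otimes\psi_y^{\le u}\big],\qquad a_j=\|Z_j\|_1^2.$$

Up to the order of the factors, $Z_j=\sum_xp(x)(\mathcal T_x\otimes\mathrm{id})(\tau_x^{(j)})$. Trace-norm contraction, Jensen's inequality and (6) give

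$$\sum_{j>u}a_j\le64k\log2.\tag{7}$$

*The past.* Regard the factor carrying $G_j$ as $R$. By (2), $Z_j$ lies between $\pm2I_R\otimes\mathbb E\psi_y^{\le u}$. The bounding operator is fair by Lemma 4 and has trace $2D$.

For $i\le u$ we have $Z_j^{(i)}=\mathbb E[G_j\otimes G_i]$, whose trace against the swap operator is $c_{ij}$. Hence $|c_{ij}|\le\|Z_j^{(i)}\|_1$, and Lemma 6 gives

$$\sum_{i\le u}c_{ij}^2\le32\,a_j\log\frac{16D^2}{a_j}=32\left(a_jL+a_j\log\frac{16}{na_j}\right)\le32\left(a_jL+\frac{16}{en}\right).$$

If $k=0$, every $Z_j$ vanishes by (7), and so does every $c_{ij}$. If $k\ge1$, sum over $j$. Since $L\ge\log8>2$, the total is at most $32(45kL+6)\le1600kL$. ∎

*Proof of Proposition 3.* A pair $i<j$ is separated by exactly $j-i$ cuts. Summing Lemma 7 over $u$ gives

$$\sum_{i<j}(j-i)\,c_{ij}^2\le1600\,nkL.$$

Also $\sum_{i<j}(j-i)^{-1}\le n(1+\log n)\le nL$. By Cauchy–Schwarz, $\sum_{i<j}|c_{ij}|\le40n\sqrt kL$. With (2), this yields

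$$F=\sum_ic_{ii}+2\sum_{i<j}c_{ij}\le4n+80n\sqrt k\,L.$$

For the other bound, take an orthonormal basis $\{X_a\}$ of $\mathcal V$. Let $Y_{a,i}$ be $\Lambda^{-1/2}X_a\Lambda^{-1/2}$ acting on $B_i$, and let $\gamma=\mathbb E\psi_y$. By (1),

$$F=\sum_a\mathbb E\Big(\operatorname{tr}\psi_y\sum_iY_{a,i}\Big)^2\le\sum_a\operatorname{tr}\gamma\Big(\sum_iY_{a,i}\Big)^2=\sum_{a,i}\operatorname{tr}\gamma\,Y_{a,i}^2.$$

The cross terms vanish by fairness. Completing $\{X_a\}$ to a basis of all Hermitian matrices shows that $\sum_aX_a^2\le DI$. Hence $\sum_aY_{a,i}^2\le4DI$, and $F\le4nD$. ∎

### 5.4 Information gain and the lower bound

Let $\nu=\dim\mathcal V=d_1^2(d_2^2-1)\ge3D^2/4\ge3$. Fix a $1/4$-net $\mathcal N$ of the unit sphere of $\mathbb C^D$ with $|\mathcal N|\le81^D$. For Hermitian $X$,

$$\|X\|\le2\max_{v\in\mathcal N}|v^\dagger Xv|.\tag{8}$$

If $g$ is a standard Gaussian vector in $\mathcal V$, each $v^\dagger gv$ has variance at most one. Thus

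$$\Pr[\|g\|>8\sqrt D]\le2\cdot81^De^{-8D}\le\tfrac12.\tag{9}$$

Let $\varepsilon\le1/19200$ and $s=1200\,\varepsilon/\sqrt D$. The prior $\mu$ is the law of $\Theta=sg$ conditioned on $\|\Theta\|\le1/2$. By (9), its density is at most $2(2\pi s^2)^{-\nu/2}$.

Take a successful agent, and fix a seed for which its success probability under $\mu$ is at least $2/3$.

**Information available**: A Gaussian of variance $s^2$ restricted to a convex set satisfies the log-Sobolev inequality $\operatorname{Ent}_\mu f\le\frac{s^2}2\int\|\nabla f\|_2^2/f\,d\mu$ [27]. Apply it to $f(\Theta)=p_\Theta(y)$ and sum over $y$. Proposition 3 gives

$$I(\Theta;y)\le2s^2n\min\{D,\ 1+20\sqrt k\,L\}.\tag{10}$$

This bounds the expected total reward of every Kullback–Leibler knowledge seeker with prior $\mu$ and $k$ qubits of memory.

**Information required**: Let $v_1,v_2,v_\infty$ be the volumes of the unit balls of the three norms in $\mathcal V$. By (9),

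$$(2\pi)^{-\nu/2}(8\sqrt D)^\nu v_\infty\ge\tfrac12.$$

The operator-norm ball lies in the polar of the trace-norm ball. The Blaschke–Santaló inequality therefore gives $v_1v_\infty\le v_2^2\le(2\pi e/\nu)^\nu$.

The channels with parameters $\Theta,\Theta'$ have diamond distance at least $\|\Theta-\Theta'\|_1/D$. So the parameters for which a given estimate succeeds lie in a trace-norm ball of radius $2\varepsilon D$ in $\mathcal V$. Their prior mass is at most

$$2(2\pi s^2)^{-\nu/2}(2\varepsilon D)^\nu v_1\le4\left(\frac{16e\,\varepsilon D^{3/2}}{\nu s}\right)^\nu\le4\left(\frac{58}{1200}\right)^\nu\le e^{-2\nu}.$$

Fano's inequality gives $I(\Theta;y)\ge\frac23\cdot2\nu-\log2\ge\nu$. Comparing with (10),

$$n\min\{D,\ 1+20\sqrt k\,L\}\ge c\,D^3/\varepsilon^2.$$

If $n\ge D^3/\varepsilon^2$ there is nothing to prove. Otherwise $L\le5\log(D/\varepsilon)$, and the lower bound of Theorem 1 follows. ∎

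## 6 Tomography with bounded memory

### 6.1 General processes

The agent prepares one copy of the Choi state $\rho$ per query. It processes blocks of $t\le D^2$ copies as follows.

1. Measure the Young diagram $\lambda$ in the Schur–Weyl decomposition of $(\mathbb C^D)^{\otimes t}$. Keep the irreducible $U(D)$-module $V_\lambda$. Let $\ell$ be the number of rows of $\lambda$.
2. Embed $V_\lambda$ in $\mathrm{Sym}^t(\mathbb C^D\otimes\mathbb C^\ell)$ by a $U(D)$-equivariant isometry. One exists by the Cauchy decomposition of this symmetric power.
3. View that space as the $t$-photon sector of $D\ell$ modes, and heterodyne every mode. Arrange the outcomes in a $D\times\ell$ matrix $\Gamma$.
4. Record $\hat\rho=(\Gamma\Gamma^\dagger-\ell I)/t$.

**Lemma 8.** *For a unit vector $v$, $q=v^\dagger\rho v$ and $|s|\le1/4$,*

$$\log\mathbb E\,e^{st(v^\dagger\hat\rho v-q)}\le4s^2(\sqrt t+tq).$$

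*Proof.* For one mode with coherent states $|w\rangle$ and number operator $\hat N$,

$$\frac1\pi\int e^{s|w|^2}|w\rangle\langle w|\,d^2w=(1-s)^{-\hat N-1}.$$

Apply this to the $\ell$ modes spanning $v\otimes\mathbb C^\ell$, and let $N_v$ be their total photon number. With $a=-\log(1-s)$, the expectation in the lemma equals

$$e^{-stq}\,\mathbb E\,e^{(a-s)\ell+aN_v}\le e^{-stq}\big(\mathbb E\,e^{2s^2\ell}\big)^{1/2}\big(\mathbb E\,e^{2aN_v}\big)^{1/2}.\tag{11}$$

Here we used $a-s\le s^2$ and Cauchy–Schwarz.

By equivariance, $N_v$ corresponds to $\sum_i(vv^\dagger)_i$ on the original copies. This operator commutes with the measurement of $\lambda$. So $N_v$ is unconditionally binomial with parameters $t$ and $q$, and

$$\log\mathbb E\,e^{2aN_v}\le tq\big((1-s)^{-2}-1\big)\le tq(2s+5s^2).$$

The diagram $\lambda$ is distributed as the RSK shape of $t$ independent letters drawn from the spectrum of $\rho$ [4]. Thus $\ell$ is the length of a longest strictly decreasing subsequence. A union bound gives

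$$\Pr[\ell\ge m]\le\binom tm\frac1{m!}\le\frac{t^m}{(m!)^2}.$$

Hence $\mathbb E\,e^\ell\le\sum_m(et)^m/(m!)^2\le e^{2\sqrt{et}}$. By Jensen's inequality, $\log\mathbb E\,e^{2s^2\ell}\le4s^2\sqrt{et}$. Substituting both bounds into (11) proves the lemma. ∎

*Proof of the upper bounds in Theorem 1.* Let $\bar\rho$ be the average over $n/t$ blocks. Put $A=\rho+I/D$ and $\xi=\varepsilon/8$. Since $t\le D^2$,

$$t^{-1/2}+q\le(D/\sqrt t)\,v^\dagger Av.$$

Apply Chernoff's bound with $s=\pm\xi\sqrt t/(8D)$, and use $v^\dagger Av\ge1/D$:

$$\Pr\big[|v^\dagger(\bar\rho-\rho)v|>\xi\,v^\dagger Av\big]\le2\exp\left(-\frac{n\xi^2\sqrt t}{16D^2}\right).$$

Let $n$ be the least multiple of $t$ that is at least $128D^3/(\xi^2\sqrt t)$. Take a union bound over $v\propto A^{-1/2}u$ for $u\in\mathcal N$. By (8), with probability at least $1-2(81e^{-8})^D>0.99$,

$$-2\xi A\le\bar\rho-\rho\le2\xi A.$$

Let $\bar{\mathcal E}$ be the map with normalized Choi matrix $\bar\rho$. Then both maps $2\xi(\mathcal E+\mathcal E_I)\pm(\bar{\mathcal E}-\mathcal E)$ are completely positive. On any input state with a reference system, the output of $\bar{\mathcal E}-\mathcal E$ therefore lies between $\pm T$ for some $T\ge0$ of trace $4\xi$. So $\|\bar{\mathcal E}-\mathcal E\|_\diamond\le4\xi$. The agent outputs a channel nearest to $\bar{\mathcal E}$, which has error at most $\varepsilon$.

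At most $t-1$ copies are stored between queries. We may thus take $t=\min\{D^2,\,1+\lfloor k/\log_2D\rfloor\}$, which gives the displayed upper bound.

If $k\ge2D^2$, take $t=D^2$ and perform step 1 sequentially, as in [28]. After each copy, measure the irreducible component and keep only that module. Its dimension is at most $\dim\mathrm{Sym}^t(\mathbb C^{D^2})\le2^{D^2+t}\le2^k$. ∎

### 6.2 States of low rank

*Proof of Theorem 2.* Even unrestricted learners need $\Omega(Dr/\varepsilon^2)$ copies [29]. The other term of the lower bound is Theorem 1 for states on a known $r$-dimensional subspace.

For the upper bound it suffices to reach error $O(\varepsilon)$ and rescale $\varepsilon$. We use the following result of [30]. Measuring each of $n$ copies of a rank-$r$ state with the uniform POVM gives trace-norm error $O(r\sqrt{D/n})$ with probability $0.99$. At the cost of a factor two, the estimate can be taken to be a state of rank at most $r$.

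Let $n$ be the least multiple of $r^2$ that is at least $Dr/\varepsilon^2$. Each of the four stages uses fresh copies of the unknown state $\rho$.

**Stage 1, a coarse estimate**: From $n$ copies obtain a state $\rho_0=\sum_{a\le r}\lambda_a|a\rangle\langle a|$ with

$$\delta:=\|\rho-\rho_0\|_1=O(\sqrt r\,\varepsilon).$$

Put $P=\sum_{a\le r}|a\rangle\langle a|$ and $Q=I-P$. Let $\{|b\rangle\}_{b>r}$ be an orthonormal basis of the range of $Q$.

**Stage 2, the block $P\rho P$**: Map each copy to the $(r+1)$-dimensional state $P\rho P\oplus\operatorname{tr}(Q\rho)$, and apply Section 6.1. Error $\varepsilon$ costs $O\big((r^2+r^3\sqrt{\log r/k})/\varepsilon^2\big)$ copies.

**Stage 3, the block $Q\rho Q$**: This block has rank at most $r$ and trace $\eta\le\delta$. Measure $\{P,Q\}$ on $n$ copies, and apply the uniform POVM to the $n'$ copies that give $Q$. Estimate their state and multiply by $n'/n$, or output zero if $n'=0$.

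By the inequalities of Markov and Chebyshev, with probability $0.98$ we have $n'\le100\eta n$ and $|n'/n-\eta|=O(n^{-1/2})$. The error is then

$$O\big(n^{-1/2}+r\sqrt{Dn'}/n\big)=O(\varepsilon+\varepsilon\sqrt{r\delta})=O(\varepsilon).$$

**Stage 4, the block $X=Q\rho P$**: Use a memory with orthonormal basis $|0\rangle$ and $|a,b\rangle$ for $a\le r<b$. Its dimension is $1+r(D-r)\le2^k$. Set

$$\mu_a=\lambda_a+\frac1r,\qquad\Sigma=\sum_a\frac1{\mu_a},\qquad\alpha_a=(\Sigma\mu_a)^{-1/2},\qquad|\chi_b\rangle=\sum_a\alpha_a|a,b\rangle|a\rangle.$$

Then $\sum_a\mu_a=2$ and $r^2/2\le\Sigma\le r^2$. The vectors $|0\rangle|b\rangle$ and $|\chi_b\rangle$ are orthonormal. Let $U$ exchange $|0\rangle|b\rangle$ with $|\chi_b\rangle$ for each $b$, and fix their orthogonal complement.

A block starts with the memory in $|0\rangle$. For each of $m=r^2$ copies, it applies $U$ to the memory and the copy, then discards the copy. Let $\sigma$ be the final memory state, and put $f_{ab}=\langle a,b|\sigma|0\rangle$.

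We expand $f_{ab}$ around $\rho_0$, using three facts.

- Copies of $\rho_0$ leave the memory in $|0\rangle$.
- Substituting $|b\rangle\langle a|$ for a copy maps $|0\rangle\langle0|$ to $\alpha_a|a,b\rangle\langle0|$.
- Each later copy of $\rho_0$ multiplies $|a,b\rangle\langle0|$ by $1-\lambda_a\alpha_a^2$.

The third fact follows from the identity, valid for $a'\le r$,

$$U|a,b\rangle|a'\rangle=|a,b\rangle|a'\rangle+\mathbf 1_{a=a'}\,\alpha_a\big(|0\rangle|b\rangle-|\chi_b\rangle\big).$$

Count one excitation for a memory orthogonal to $|0\rangle$, and one for a copy in the range of $Q$. The unitary $U$ conserves this count. So only the block $Q(\rho-\rho_0)P=X$ contributes to $f_{ab}$ at first order.

Along the segment from $\rho_0$ to $\rho$, the second derivative of the $m$-th tensor power has trace norm at most $m^2\delta^2$. Channels contract the trace norm, so Taylor's theorem gives

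$$f_{ab}=\kappa_aX_{ba}+e_{ab},\qquad\kappa_a=\alpha_a\sum_{j=0}^{m-1}(1-\lambda_a\alpha_a^2)^j,\qquad\sum_{a,b}|e_{ab}|^2\le m^4\delta^4.$$

Since $\lambda_a\alpha_a^2\le1/\Sigma$ and $m\ge\Sigma$, we have $\kappa_a\ge\alpha_a\Sigma/2$. Hence $\kappa_a^{-2}\le8\mu_a/m\le16/m$.

View the memory as the vacuum and one-photon states of $r(D-r)$ modes, and heterodyne them. The outcomes satisfy $\mathbb Ew_{ab}=f_{ab}$ and $\mathbb E|w_{ab}|^2\le2$. Let $\hat X_{ba}$ be the average of $w_{ab}/\kappa_a$ over $n/m$ blocks. Adding the variance and the squared bias,

$$\mathbb E\|\hat X-X\|_2^2\le\sum_{a,b}\frac{2m}{n\kappa_a^2}+16m^3\delta^4\le\frac{32D}n+16r^6\delta^4.$$

The matrix $\hat X-X$ has rank at most $r$, so

$$\mathbb E\|\hat X-X\|_1^2=O(\varepsilon^2+r^9\varepsilon^4)=O(\varepsilon^2).$$

By Markov's inequality, the error is $O(\varepsilon)$ with probability $0.99$.

Finally, assemble the blocks, using $\hat X^\dagger$ for $P\rho Q$, and output a nearest state. Its error is $O(\varepsilon)$ with probability above $2/3$. ∎

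## 7 Conclusion

Theorem 1 identifies the frontier on which an agent such as QKSA can trade accuracy, quantum space and query time. For a process on $q$ qubits it is $\widetilde\Theta\big(64^q/(\varepsilon^2\sqrt{k+1})\big)$ queries, until $k$ reaches about $16^q$. A memory of $\mathrm{poly}(q)$ qubits saves only a factor $\mathrm{poly}(q,\log(1/\varepsilon))$, however long it stays coherent.

### 7.1 Choice of strategy

QKSA leaves the choice of strategy to a search. For costs of the form $(k+1)^\alpha n$ with $\alpha\ge0$, Theorem 1 gives the optimum up to logarithmic factors. An agent without memory is optimal when $\alpha\ge1/2$, and one with $2D^2$ qubits is optimal when $\alpha\le1/2$.

A promise of low rank changes this conclusion. In the range of Theorem 2 with $r\le\sqrt D$, logarithmically many qubits already save a factor of order $r$.

### 7.2 Future work

- **Logarithmic factors**: The bounds of Theorem 1 match up to constants at $k=0$ and for $k\ge2D^2$. In between they differ by at most $O(\log(D/\varepsilon)\sqrt{\log D})$.
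- **Coarse precision**: Theorem 2 assumes $\varepsilon=O(r^{-9/2})$. The trade-off for larger errors remains open.
- **Low Kraus rank**: The upper bound of Theorem 2 applies to Choi states in trace norm. We have not proved a diamond-norm version.
- **Other resources**: Gate count, program length and energy are not bounded here.
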